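\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\title[Equal Sums of Real Powers]{Paucity for Equal Sums of Powers with a Real Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $s\geq 2$, $0<\epsilon<1$ and every real $\theta\geq (s/\epsilon)^{As^2}$, where $A$ is an absolute constant, we show that the inequality
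\[ |x_1^{\theta}+\cdots+x_s^{\theta}-y_1^{\theta}-\cdots-y_s^{\theta}|\leq 1 \]
has $s!\,N^s+O(N^{s-1+\epsilon})$ solutions in positive integers up to $N$. For a prescribed non-integer exponent, a bound of the diagonal order of magnitude was previously available only in four variables, by a theorem of Robert and Sargos. We deduce an asymptotic formula for the number of integers which are sums of $s$ numbers $\lfloor x^\theta\rfloor$. We also prove that, for each $\ell$ and every sufficiently large real $\theta$, the sequence $(\alpha x^\theta)$ has Poissonian $\ell$-point correlations modulo one for almost all $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in additive number theory, going back to Hooley's work \cite{Hoo} of 1963 on sums of two cubes, is that coincidences between short sums of high powers are almost always trivial. For a real exponent $\theta>1$, the natural object of study is the number $I_{s,\theta}(N;\delta)$ of solutions to
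\begin{equation}\label{eq:main}
|x_1^{\theta}+\cdots+x_s^{\theta}-y_1^{\theta}-\cdots-y_s^{\theta}|\leq\delta
\end{equation}
in integers $1\leq x_i,y_i\leq N$. A solution is \emph{diagonal} if the $y_i$ are a permutation of the $x_i$. There are $s!\,N^s+O(N^{s-1})$ of these, and for fixed $\delta$ one expects them to dominate once $\theta>s$.

For integer $\theta$ and $\delta=0$, this was proved by Browning and Heath-Brown \cite{BHB} when $s=3$ and $\theta\geq33$, and by Salberger and Wooley \cite{SW} for every $s$ when $\theta\geq(2s-1)^{4s}$. For irrational $\theta$, Harrison \cite{Har} has treated the case $\delta=0$ by o-minimal point counting. Applications to exponential sums require $\delta>0$, however. Here Robert and Sargos \cite{RS} proved that $I_{2,\theta}(N;1)\ll N^{2+\epsilon}+N^{4-\theta+\epsilon}$. There are also sharp results when $s$ is large in terms of $\theta$ (see for example \cite{Pou}), but in that range the diagonal is negligible. To our knowledge, the bound $I_{s,\theta}(N;1)\ll N^{s+\epsilon}$ has not been obtained for any $s\geq3$ and any prescribed non-integer $\theta$. We establish it, with an asymptotic formula, for every $s$ and all large $\theta$. Throughout, we put $A=20000$.

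\begin{theorem}\label{thm:main}
Let $s\geq2$ and $0<\epsilon<1$, and let $\theta\geq(s/\epsilon)^{As^2}$ be real. Uniformly for $0\leq\delta\leq N$, the inequality \eqref{eq:main} has $O(N^{s-1+\epsilon})$ non-diagonal solutions. In particular,
\[ I_{s,\theta}(N;\delta)=s!\,N^s+O(N^{s-1+\epsilon}). \]
\end{theorem}

The exponent $s-1$ is best possible. For $m\geq3$ the equation $1+(m+1)^\theta=2m^\theta$ has a root $\theta>1$, which tends to infinity with $m$. For this $\theta$, the multiples of $(1,m+1;m,m)$, together with $s-2$ matched pairs, give $\gg N^{s-1}$ non-diagonal solutions.

Theorem \ref{thm:main} comes from a description of the solutions of a much wider class of inequalities. To state it, we need one piece of terminology. Given real numbers $c_1,\ldots,c_n$ and $\delta\geq0$, consider
\begin{equation}\label{eq:gen}
|c_1u_1x_1^\theta+\cdots+c_nu_nx_n^\theta|\leq\delta,\qquad 1\leq x_i\leq N,\quad 1\leq|u_i|\leq N,
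\end{equation}
where both the $x_i$ and the $u_i$ are integer variables.

\begin{definition}
Let $\cR$ be a set of positive rationals and let $\lambda\geq0$. A solution of \eqref{eq:gen} \emph{splits} with ratios in $\cR$ and error $\lambda$ if $\{1,\ldots,n\}$ can be partitioned into blocks $B$, each of which satisfies
\[ \frac{x_i}{x_j}\in\cR\quad(i,j\in B)\qquad\text{and}\qquad\Big|\sum_{i\in B}c_iu_ix_i^\theta\Big|\leq\lambda. \]
\end{definition}

\begin{theorem}\label{thm:general}
Let $n\geq2$ and $0<\epsilon<1$. There is a number $C=C(n,\epsilon)\leq(n/\epsilon)^{560n^2}$ with the following property. Suppose that the real number $\theta$ is not a fraction $a/b$ with $|a|\leq C$ and $1\leq b\leq C$. Then for all $c_1,\ldots,c_n$, $\delta$ and $N$ there is a set $\cR$ with $|\cR|\ll_{n,\epsilon,\theta}N^\epsilon$ such that every solution of \eqref{eq:gen} splits with ratios in $\cR$ and error $N^C\delta$.
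\end{theorem}

The essential feature is that $C$ does not depend on $\theta$, so that the loss of $N^C$ is harmless when $\theta$ is large. No Diophantine condition is imposed on $\theta$ or on the $c_i$.

Our first application concerns Piatetski-Shapiro sequences. Let $R_{s,\theta}(m)$ be the number of representations $m=\lfloor x_1^\theta\rfloor+\cdots+\lfloor x_s^\theta\rfloor$ with $x_i\in\mathbb N$.

\begin{corollary}\label{cor:PS}
Under the hypotheses of Theorem \ref{thm:main}, one has $R_{s,\theta}(m)\ll m^{\epsilon/\theta}$. Moreover, the number of $m\leq X$ with $R_{s,\theta}(m)>0$ is
\[ \frac{\Gamma(1+1/\theta)^s}{s!\,\Gamma(1+s/\theta)}X^{s/\theta}+O\big(X^{(s-1+\epsilon)/\theta}\big). \]
\end{corollary}

The second concerns local statistics modulo one. For a real sequence $(\xi_x)$ and a compactly supported function $f$ on $\R^{\ell-1}$, put
\[ P_\ell(f,N)=\frac1N\sum_{\substack{x_1,\ldots,x_\ell\leq N\\ \text{distinct}}}\ \sum_{\mathbf m\in\Z^{\ell-1}}f\Big(\big(N(\xi_{x_i}-\xi_{x_\ell}-m_i)\big)_{1\leq i<\ell}\Big). \]
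The sequence has \emph{Poissonian $\ell$-point correlations} if $P_\ell(f,N)\to\int f$ for every continuous such $f$. For $\xi_x=\alpha x^\theta$ and almost all $\alpha$, the case $\ell=2$ is due to Rudnick and Sarnak \cite{RSar} for integers $\theta\geq2$, and to Aistleitner, El-Baz and Munsch \cite{AEM} for real $\theta>1$. Lutsko, Rome and Technau \cite{LRT} recently obtained every order $\ell$ for integer $\theta$ large in terms of $\ell$. Technau and Yesha \cite{TY} had earlier treated $\xi_x=x^\theta$ for almost all large $\theta$. We can handle every large real exponent.

\begin{corollary}\label{cor:corr}
Let $\ell\geq2$, and let $\theta\geq\ell^{A\ell^2}$ be real. For almost all $\alpha\in\R$, the sequences $(\alpha x^\theta)$ and $(\alpha\lfloor x^\theta\rfloor)$ have Poissonian $\ell$-point correlations.
\end{corollary}

The proof of Theorem \ref{thm:general} uses the determinant method of Bombieri and Pila \cite{BP} and the parametrization theorem of Pila and Wilkie \cite{PW}. Versions of this method for points lying merely close to a set appear in the work of Heath-Brown \cite{HB} and Habegger \cite{Hab}. Habegger's theorem is the closest relative of ours, and like him we pass to the frontier of a definable set in order to lower the dimension. His exponent of approximation comes from \L ojasiewicz inequalities. It is inexplicit and depends on the set, hence on $\theta$, whereas \eqref{eq:main} only supplies an accuracy of about $N^{-\theta}$. We replace those inequalities by a Wronskian estimate of the kind introduced by Voloch \cite{Vol} and by Brownawell and Masser \cite{BM}, made quantitative through the integrality of the point being counted.

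Section \ref{sec:prelim} contains three auxiliary lemmas. All of the results above are proved in Section \ref{sec:count}, and Section \ref{sec:conc} describes what remains open. We write $e(t)=e^{2\pi it}$, and $N$ is always a positive integer. The height of a polynomial is the largest modulus of its coefficients. Implied constants, and the meaning of ``large $N$'', may depend on $n$, $s$, $\ell$, $\epsilon$ and $\theta$, but never on $\delta$ or the $c_i$.

\section{Preliminary Lemmas}\label{sec:prelim}

Fix $n\geq2$ and $0<\epsilon<1$, and put
\[ d=2n,\quad T=\lceil3d^2/\epsilon\rceil,\quad D=T^d,\quad L=(2D)^{d+1},\quad\nu=3L^3,\quad C=L^{16}. \]
Since $2T\leq(n/\epsilon)^7$ and $16d(d+1)\leq80n^2$, we have $C\leq(n/\epsilon)^{560n^2}$. Also $C$ increases with $n$. We use without comment that $L>D^d$ and $L>1000d^2$. Let $\cE$ be the finite set of fractions $a/b$ with $|a|\leq\nu$ and $1\leq b\leq\nu$.

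``Definable'' means definable in the real exponential field, which is o-minimal by Wilkie's theorem \cite{Wil}. We quote the following facts.

\begin{itemize}
\item[(F1)] A non-empty definable set $\Omega$ satisfies $\dim(\overline\Omega\setminus\Omega)<\dim\Omega$, and projections do not increase dimension \cite[Chapter 4, \S1]{vdD}.
\item[(F2)] Let $(Y_w)$ be a definable family of subsets of $[-2,2]^m$ of dimension less than $m$, and let $b\in\mathbb N$. Then each $Y_w$ is the union of the images of $O(1)$ maps on $(0,1)^{m-1}$ of class $C^b$, whose derivatives of order at most $b$ are $O(1)$. The constants depend only on $b$ and the family \cite[Corollary 5.2]{PW}.
\item[(F3)] The degrees of the irreducible components of the complex zero set of non-constant polynomials $Q_1,\ldots,Q_k$ have sum at most $\prod\deg Q_j$. A linear image in $\C^m$ of an algebraic set of dimension less than $m$ and degree at most $L$ lies in a hypersurface of degree at most $L$ \cite{Hei}.
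\end{itemize}

The first lemma is the usual determinant estimate, with room for a small perturbation of the points.

\begin{lemma}\label{lem:det}
Let $1\leq m\leq d$, let $(Y_w)$ be as in {\rm(F2)}, and let $N$ be large in terms of the family. For every $w$, the points $\bz\in\Z^m\cap[-N,N]^m$ with $\dist(\bz/N,Y_w)\leq N^{-L}$ lie on the zero sets of $O(N^{\epsilon/d})$ non-zero integer polynomials of degree at most $D$ and height at most $N^{L-1}$.
\end{lemma}

\begin{proof}
Let $K=\binom{D+m}{m}$ be the number of monomials of degree at most $D$ in $m$ variables, and put $b=TD$. The number of monomials of degree less than $b$ in $m-1$ variables is
\[ \binom{b+m-2}{m-1}\leq T^{m-1}\binom{D+m-1}{m-1}=\frac{mT^{m-1}}{D+m}K\leq\frac K2. \]
Apply (F2), and cut the domain of each map $\phi$ into cubes of side at most $N^{-3/T}$. This gives $O(N^{3d/T})=O(N^{\epsilon/d})$ cubes in all.

Fix a cube, and take any $K$ of our points for which $\bz/N$ is within $2N^{-L}$ of its image. Form the $K\times K$ matrix of the values of the $K$ monomials at the points $\bz/N$. Compose each monomial with $\phi$ and replace it by its Taylor polynomial of degree $b-1$ about the centre of the cube. This changes each entry by $O(N^{-3b/T}+N^{-L})=O(N^{-3D})$, and produces a matrix with bounded entries and rank at most $K/2$. Expanding by rows, we see that the original determinant is $O(N^{-3DK/2})$. The corresponding determinant at the points $\bz$ is an integer, and is larger by a factor of at most $N^{DK}$. It therefore vanishes.

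It follows that the matrix of monomial values at all the points attached to the cube has rank less than $K$. It has a non-zero kernel vector whose entries are, up to sign, zero or minors of the matrix. These are at most $K!\,N^{DK}\leq N^{L-1}$, because $DK\leq L/2$.
\end{proof}

Next we bound the order of vanishing of a sum of real powers along an algebraic curve. The coordinates on $\C^d$ are $x_1,\ldots,x_n,u_1,\ldots,u_n$.

\begin{lemma}\label{lem:wronski}
Let $t\mapsto(\mathbf x(t),\mathbf u(t))$ be a holomorphic map, with non-zero derivative at $t=0$, into an irreducible algebraic curve of degree at most $L$ in $\C^d$. Assume that $x_i(0)>0$ and $u_i(0)\neq0$ for all $i$. Let $J\subseteq\{1,\ldots,n\}$ have the following property: if $J'\subseteq J$ and all the ratios $x_i(t)/x_j(t)$ with $i,j\in J'$ are constant, then the functions $u_j(t)$ with $j\in J'$ are linearly independent. Then for $\vartheta\in\R\setminus\cE$, every non-trivial linear combination of the functions
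\[ y_j(t)=u_j(t)x_j(t)^\vartheta\qquad(j\in J) \]
vanishes at $t=0$ to order at most $\nu$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the smooth projective model of the curve, so that $t$ is a local coordinate at a point of $\Sigma$. The genus $g$ of $\Sigma$ is at most $L^2/2$, and each coordinate function has at most $L$ zeros and $L$ poles, counted with multiplicity. If $S$ is the set of all these zeros and poles, then $2g-2+|S|\leq2L^2$.

For $J'\subseteq J$ with $|J'|=r\geq1$, consider the normalized Wronskian
\[ W_{J'}=\det\big(y_j^{(\mu)}/y_j\big)_{0\leq\mu<r,\ j\in J'}\,(dt)^{\binom r2}. \]
It does not depend on the local coordinate, nor on the branches of the $y_j$. The entry $y_j^{(\mu)}/y_j$ is holomorphic off $S$ and has poles of order at most $\mu$ on $S$. Hence $W_{J'}$ is a global section of the $\binom r2$-th power of the line bundle of differentials with at most simple poles on $S$. It is non-zero exactly when the $y_j$ with $j\in J'$ are linearly independent. In that case it has $\binom r2(2g-2+|S|)\leq2L^3$ zeros.

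Suppose that the $y_j$ are dependent, and let $J'$ index a minimal dependent set. Take distinct $i,j\in J'$. By the linear relation, the ordinary Wronskians of the sets $J'\setminus\{i\}$ and $J'\setminus\{j\}$ are proportional. Thus $y_i/y_j$ is a constant multiple of $W_{J'\setminus\{i\}}/W_{J'\setminus\{j\}}$. It therefore extends to a meromorphic function $h$ on $\Sigma$ with at most $2L^3$ zeros and at most $2L^3$ poles, and
\[ d\log h=d\log(u_i/u_j)+\vartheta\,d\log(x_i/x_j). \]
If $x_i/x_j$ is non-constant, it has a zero of some order $b$ with $1\leq b\leq2L$. Comparing residues there, we find that $\vartheta b$ is an integer of modulus at most $2L^3+2L\leq\nu$. This is impossible, since $\vartheta\notin\cE$. So all the ratios $x_i/x_j$ with $i,j\in J'$ are constant. The relation among the $y_j$ then gives a relation among the $u_j$, contrary to hypothesis.

Consequently $W_J\neq0$. If a non-trivial combination of the $y_j$ vanishes to order $k$ at $t=0$, then $W_J$ vanishes there to order at least $k-n+1$. Hence $k\leq2L^3+n-1\leq\nu$.
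\end{proof}

The last lemma is a standard form of Liouville's inequality. It will spare us any Diophantine hypothesis on $\theta$.

\begin{lemma}\label{lem:liou}
Let $I$ be a compact interval with rational endpoints. If an integer polynomial $G$ of degree at most $k$ and height at most $H$ is positive on $I$, then $\min_IG\gg_{k,I}H^{-2k}$.
\end{lemma}

\begin{proof}
If the minimum is attained at an endpoint, it is a positive rational with bounded denominator. Otherwise $G$ is non-constant and the minimum is attained at a root $\xi$ of $G'$. The minimal polynomial $g\in\Z[X]$ of $\xi$ divides $G'$, so its Mahler measure satisfies $M(g)\ll H$. Since $G(\xi)\neq0$, the resultant of $g$ and $G$ is a non-zero integer. At each conjugate $\xi'$ of $\xi$ we have $|G(\xi')|\ll H\max\{1,|\xi'|\}^k$. Therefore
\[ 1\leq|\operatorname{Res}(g,G)|\ll G(\xi)H^kM(g)^k\ll G(\xi)H^{2k}.\qedhere \]
\end{proof}

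\section{Counting Estimates}\label{sec:count}

We first describe the plan. The solutions of \eqref{eq:gen} will be confined to algebraic varieties of smaller and smaller dimension. Suppose that a solution lies on a variety of dimension $m$, and move away from it along a very short algebraic arc inside that variety. If the inequality fails somewhere on the arc, then the solution is very close to a definable set of dimension less than $m$. Lemma \ref{lem:det} then supplies one more polynomial equation. If instead the inequality holds on the whole arc, then Lemmas \ref{lem:wronski} and \ref{lem:liou} force the solution to split. The process stops after at most $d$ steps.

Fix $\theta\in\R\setminus\cE$, and write $F(\mathbf x,\mathbf u)=\sum_ic_iu_ix_i^\theta$. A \emph{chain} $\cQ$ of dimension $m$, where $0\leq m\leq d$, consists of an ordering $z_1,\ldots,z_d$ of the variables $x_i,u_i$, together with non-constant polynomials
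\[ Q_j\in\Z[z_1,\ldots,z_j]\qquad(m<j\leq d) \]
of degree at most $D$ and height at most $N^L$. Put $\Delta=\prod_{j>m}\partial Q_j/\partial z_j$ and $\pi(\bz)=(z_1,\ldots,z_m)$. A point is \emph{regular} for $\cQ$ if all the $Q_j$ vanish there and $\Delta$ does not.

Near a regular point, the zero set of the $Q_j$ is a graph over the first $m$ coordinates. Such a point thus lies on a unique irreducible component of the complex zero set, and this component has dimension $m$. By (F3) there are at most $L$ components, each of degree at most $L$. Let $\cR(\cQ)$ be the set of positive rationals which occur as the constant value of some ratio $x_i/x_j$ on some component. Then $|\cR(\cQ)|\leq n^2L$.

Finally, let $\Omega$ be the set of real regular points with $0<x_i<2N$ and $|u_i|<2N$ for all $i$, at which $|F|>\delta$. Define
\[ Y(\cQ)=N^{-1}\pi(\overline\Omega\setminus\Omega)\subseteq[-2,2]^m. \]
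By (F1) we have $\dim Y(\cQ)<m$. For a given $m$ and a given ordering, these sets belong to one definable family, whose parameters are $N$, $\delta$, the $c_i$ and the coefficients of the $Q_j$.

\begin{lemma}\label{lem:step}
Let $N$ be large, and let $\ba$ be a solution of \eqref{eq:gen} which is regular for a chain $\cQ$ of dimension $m\geq1$. Then either
\[ \dist\big(\pi(\ba)/N,Y(\cQ)\big)\leq N^{-L}, \]
or $\ba$ splits with ratios in $\cR(\cQ)$ and error $N^C\delta$.
\end{lemma}

\begin{proof}
Let $V$ be the component containing $\ba$. Put $i$ and $j$ in the same block when $x_i/x_j$ is constant on $V$. The ratios within a block at $\ba$ then belong to $\cR(\cQ)$.

\emph{Choice of a direction.} If $i$ and $j$ lie in different blocks, the hyperplane $x_j(\ba)x_i=x_i(\ba)x_j$ meets $V$ in a set of dimension $m-1$ and degree at most $L$. By (F3), the image of this set under $\pi$ lies in a hypersurface $h_{ij}=0$ of degree at most $L$. Choose a non-zero $\mathbf v\in\Z^m$ with $|\mathbf v|\ll1$ at which the top-degree form of no $h_{ij}$ vanishes. Then the line $\pi(\ba)+\C\mathbf v$ lies in none of these hypersurfaces.

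\emph{Construction of the arc.} The matrix $(\partial Q_j/\partial z_i)_{i,j>m}$ is triangular with determinant $\Delta$. By Cramer's rule there are $\Psi_1,\ldots,\Psi_d\in\Z[\bz]$ with
\[ \Psi_i=v_i\Delta\quad(i\leq m),\qquad\sum_{i=1}^d\Psi_i\frac{\partial Q_j}{\partial z_i}=0\quad(j>m). \]
Put $\Phi_i=\Psi_i\prod_{k\neq i}z_k$, and let $\bz(t)$ be the solution of
\begin{equation}\label{eq:flow}
z_i'(t)=z_i(t)\Phi_i(\bz(t))\quad(1\leq i\leq d),\qquad\bz(0)=\ba.
\end{equation}
On the polydisc of radius $1/2$ about $\ba$, the $\Phi_i$ and the first derivatives of $\Delta$ are $O(N^{d(L+D+1)})$, and so at most $N^{L^2}$. Hence $\bz(t)$ is holomorphic for $|t|\leq t_1=N^{-3L^2}$, and there
\begin{equation}\label{eq:close}
\max_i|z_i(t)-a_i|\leq2N^{1-2L^2}.
\end{equation}
The $Q_j$ are constant along the flow. Since $\Delta(\ba)$ is a non-zero integer, \eqref{eq:close} shows that $\Delta(\bz(t))\neq0$. Thus $\bz(t)$ is a regular point of $V$, and it is real for real $t$.

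The coordinates of $\ba$ are non-zero, so $\pi(\bz(t))$ moves along the line $\pi(\ba)+\C\mathbf v$ with non-zero initial velocity. Therefore $\bz(t)$ parametrizes a branch of a curve cut out by the $Q_j$ and $m-1$ linear equations. This curve has degree at most $L$ by (F3). By the choice of $\mathbf v$, the ratio $x_i(t)/x_j(t)$ is constant exactly when $i$ and $j$ lie in the same block.

\emph{The two alternatives.} Suppose that $|F(\bz(t))|>\delta$ for some $t\in[-t_1,t_1]$. The set of such $t$ is then a non-empty relatively open subset of $[-t_1,t_1]$ which omits $0$. At one of its boundary points, $\bz(t)$ lies in $\overline\Omega\setminus\Omega$. By \eqref{eq:close}, the first alternative holds. From now on we may assume that the function $f(t)=F(\bz(t))$ satisfies
\begin{equation}\label{eq:small}
|f(t)|\leq\delta\qquad(-t_1\leq t\leq t_1).
\end{equation}

In each block $B$, choose a basis for the span of the functions $u_i(t)$ with $i\in B$ from among these functions. Let $J$ be the set of all the indices chosen, and put
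\[ y_j(t,\vartheta)=\frac{u_j(t)}{u_j(0)}\Big(\frac{x_j(t)}{x_j(0)}\Big)^{\vartheta}\qquad(j\in J). \]
Since the ratios within a block are constant, there are real numbers $w_j$ such that, for every block $B$,
\begin{equation}\label{eq:block}
\sum_{i\in B}c_iu_i(t)x_i(t)^\theta=\sum_{j\in J\cap B}w_jy_j(t,\theta).
\end{equation}
Let $w=\max|w_j|$. Putting $t=0$ in \eqref{eq:block}, we see that it suffices to prove $nw\leq N^C\delta$.

\emph{A large derivative.} It follows from \eqref{eq:flow} by induction that $\partial_t^\mu y_j=P_{\mu j}(\bz(t),\vartheta)y_j$, where $P_{\mu j}$ has integer coefficients and degree at most $\mu$ in $\vartheta$. Since $\ba$ is an integer point, the matrix
\[ \mathsf P(\vartheta)=\big(\partial_t^\mu y_j(0,\vartheta)\big)_{0\leq\mu\leq\nu,\ j\in J} \]
has entries in $\Z[\vartheta]$ of degree at most $\nu$. By \eqref{eq:close}, we have $y_j(t,\vartheta)\ll1$ for complex $|t|\leq t_1$ and $|\vartheta|\leq1+|\theta|$. Cauchy's estimates in both variables show that the entries have height $O(t_1^{-\nu})=O(N^{9L^5})$. Hence
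\[ G(\vartheta)=\det\big(\mathsf P(\vartheta)^{\mathsf T}\mathsf P(\vartheta)\big) \]
is an integer polynomial of degree at most $6L^4$ and height $O(N^{18L^6})$.

By Lemma \ref{lem:wronski}, the columns of $\mathsf P(\vartheta)$ are independent for every $\vartheta\in\R\setminus\cE$, so $G(\vartheta)>0$ for such $\vartheta$. Choose a compact interval about $\theta$ which has rational endpoints and avoids $\cE$. It depends only on $\theta$, $n$ and $\epsilon$. Lemma \ref{lem:liou} now gives $G(\theta)\gg N^{-216L^{10}}$. This number is the product of the squares of the singular values of $\mathsf P(\theta)$, each of which is $O(N^{9L^5})$. The least singular value is therefore at least $N^{-L^{11}}$. Since $f(t)=\sum_{j\in J}w_jy_j(t,\theta)$, we conclude that
\begin{equation}\label{eq:deriv}
\max_{0\leq\mu\leq\nu}|f^{(\mu)}(0)|\gg N^{-L^{11}}w.
\end{equation}

\emph{Taylor expansion.} Let $f_\nu$ be the Taylor polynomial of $f$ of degree $\nu$ at $0$, and put $t_0=N^{-L^{12}}$. By \eqref{eq:deriv} and the equivalence of norms on polynomials of degree at most $\nu$,
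\[ \max_{-t_0\leq t\leq t_0}|f_\nu(t)|\gg t_0^\nu N^{-L^{11}}w. \]
On the other hand $f\ll w$ on the disc $|t|\leq t_1$. So for $|t|\leq t_0$,
\[ f(t)-f_\nu(t)\ll(t_0/t_1)^{\nu+1}w\leq t_0^\nu N^{-L^{12}+12L^5}w. \]
For large $N$ this remainder is negligible, and \eqref{eq:small} yields $\delta\gg N^{-3L^{15}-L^{11}}w$. Hence $nw\leq N^{L^{16}}\delta$, as required.
\end{proof}

We now iterate Lemma \ref{lem:step}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Since $\nu\leq C$, we have $\theta\notin\cE$. For bounded $N$ we may use a single block and let $\cR$ contain all possible ratios. So let $N$ be large. For $m=d,d-1,\ldots,0$, we construct a collection $\mathfrak C_m$ of $O(N^{(d-m)\epsilon/d})$ chains of dimension $m$ with the following property. Every solution of \eqref{eq:gen} is either regular for a chain in $\mathfrak C_m$, or splits with error $N^C\delta$ and ratios in $\cR(\cQ)$ for a chain $\cQ$ from an earlier collection. We start with $\mathfrak C_d$, which consists of the empty chain.

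Let $m\geq1$ and $\cQ\in\mathfrak C_m$. Apply Lemma \ref{lem:det} to $Y(\cQ)$, obtaining $O(N^{\epsilon/d})$ polynomials $Q(z_1,\ldots,z_m)$. Take each of these, each non-constant partial derivative $Q^*$ of it (of any order, including $0$), and each $i\leq m$. Form a chain of dimension $m-1$ by interchanging $z_i$ and $z_m$ in the ordering and adjoining $Q^*$ as $Q_m$. The height of $Q^*$ is at most $D!\,N^{L-1}\leq N^L$. Let $\mathfrak C_{m-1}$ consist of all the chains so obtained.

Suppose that a solution $\ba$ is regular for $\cQ$, but does not split with ratios in $\cR(\cQ)$ and error $N^C\delta$. By Lemma \ref{lem:step}, one of the polynomials $Q$ vanishes at $\pi(\ba)$. As $Q\neq0$, there is a derivative of least order which does not vanish at $\pi(\ba)$, and this order is positive. Write that derivative as $\partial Q^*/\partial z_i$. Then $Q^*(\pi(\ba))=0$, so $\ba$ is regular for the corresponding chain in $\mathfrak C_{m-1}$. This completes the construction.

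A regular point of a chain $\cQ$ of dimension $0$ is itself a component. Such a solution therefore splits, with a single block and ratios in $\cR(\cQ)$. We finish by taking $\cR$ to be the union of the sets $\cR(\cQ)$ over all $O(N^\epsilon)$ chains.
\end{proof}

In the applications we use the inequality
\begin{equation}\label{eq:gap}
X^\theta-x^\theta\geq X^{\theta-1}\qquad(\theta\geq1,\ 0\leq x\leq X-1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:PS}]
Put $\eta=\epsilon/(2s)$ and $C=C(2s,\eta)$. Then $C\leq(s/\epsilon)^{8960s^2}$, so that $\eta(\theta-1)\geq C+1$. Apply Theorem \ref{thm:general} with $\eta$ in place of $\epsilon$, with $n=2s$ and $c_i=\pm1$, and take $u_i=1$. Every solution of \eqref{eq:main} splits, with ratios in a fixed set of size $O(N^\eta)$ and with error
\begin{equation}\label{eq:error}
N^C\delta\leq N^{\eta(\theta-1)}.
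\end{equation}

Call a block large if one of its variables exceeds $N^\eta$. By \eqref{eq:error}, a large block has at least two elements. If it has exactly two, then \eqref{eq:gap} shows that it is a pair $x_i=y_j$. A solution with $s$ large blocks is therefore diagonal, and every other solution has at most $s-1$ large blocks. The variables in a large block are determined by one of them and by the ratios. Each remaining variable takes at most $N^\eta$ values. So there are $O(N^{s-1+2s\eta})$ non-diagonal solutions, which proves Theorem \ref{thm:main}.

To bound $R_{s,\theta}(m)$ for large $m$, take $N=\lceil(m+1)^{1/\theta}\rceil$, $n=s+1$ and $\delta=s$. Take also $c_1=\cdots=c_s=1$ and $c_{s+1}=-m$. Each representation of $m$ gives a solution of \eqref{eq:gen} with $u_i=1$ and $x_{s+1}=1$. The variables in the block of $s+1$ belong to $\cR$. Every other block has only positive terms, so its variables are at most $N^\eta$ by \eqref{eq:error}. Hence $R_{s,\theta}(m)\ll N^{s\eta}\ll m^{\epsilon/\theta}$.

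Finally, comparison with a volume shows that the number of tuples with $\sum_i\lfloor x_i^\theta\rfloor\leq X$ is
\[ \frac{\Gamma(1+1/\theta)^s}{\Gamma(1+s/\theta)}X^{s/\theta}+O(X^{(s-1)/\theta}). \]
Discard the $O(X^{(s-1)/\theta})$ tuples with a repeated entry. Discard also those whose sum is attained by a tuple other than one of their permutations. By Theorem \ref{thm:main} with $\delta=s$, the latter number $O(X^{(s-1+\epsilon)/\theta})$. Each remaining sum occurs exactly $s!$ times, and the corollary follows.
\end{proof}

For the correlations we need the full strength of Theorem \ref{thm:general}, with the $u_i$ varying. Let $\mathcal N(H)$ be the number of integer solutions of
\[ \Big|\sum_{i=1}^{2\ell}u_ix_i^\theta\Big|\leq H^2,\qquad1\leq x_i\leq H,\quad|u_i|\leq H, \]
subject to the following condition. In each of the two halves $\{1,\ldots,\ell\}$ and $\{\ell+1,\ldots,2\ell\}$, the $x_i$ are distinct, and the $u_i$ have sum zero but do not all vanish.

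\begin{lemma}\label{lem:variance}
If $\theta\geq\ell^{A\ell^2}$, then $\mathcal N(H)\ll H^{2\ell-9/10}$.
\end{lemma}

\begin{proof}
Put $\eta=1/(20\ell)$ and $C=C(2\ell,\eta)$. Then $C\leq\ell^{17000\ell^2}$, so $\eta(\theta-1)\geq C+2$. Fix the set of indices with $u_i=0$. Each of them contributes a factor $H$ from the choice of $x_i$. On the remaining indices, Theorem \ref{thm:general} splits each solution, with ratios in a fixed set of size $O(H^\eta)$ and error $H^{C+2}$. Fix the partition, and fix in each block $B$ an index $j$ for which $X=x_j$ is maximal.

There are $O(H^{(|B|-1)(1+\eta)})$ choices for the ratios in $B$ and for the $u_i$ with $i\in B\setminus\{j\}$. After $X$ has been chosen as well, $u_j$ satisfies an inequality
\begin{equation}\label{eq:pivot}
|\lambda u_j+\lambda'|\leq H^{C+2},\qquad|\lambda|\geq X^{\theta-1},
\end{equation}
in which $\lambda$ and $\lambda'$ are known. This leaves $O(1)$ values of $u_j$ when $X>H^\eta$, and $O(H)$ values otherwise. So there are $O(H^{1+\eta})$ pairs $(X,u_j)$, and the block contributes $O(H^{|B|(1+\eta)})$.

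We save a factor $H$ on the block $B$ which is treated last. If $B=\{j\}$, then $u_j$ is determined by the zero-sum condition and $X\leq H^\eta$. Otherwise take $i\in B\setminus\{j\}$, and eliminate $u_i$ by means of the zero-sum condition for its half. If $i$ and $j$ lie in different halves, we obtain \eqref{eq:pivot} with $\lambda=X^\theta$. If they lie in the same half, then $x_i<X$, and by \eqref{eq:gap} we obtain \eqref{eq:pivot} with $\lambda=X^\theta-x_i^\theta$. In every case $B$ contributes $O(H^{|B|(1+\eta)-1})$. Multiplying the contributions gives $\mathcal N(H)\ll H^{2\ell-1+2\ell\eta}$.
\end{proof}

The passage from this bound to Corollary \ref{cor:corr} is the variance method of \cite{RSar,RZ}.

\begin{proof}[Proof of Corollary \ref{cor:corr}]
Let $b_x$ be either $x^\theta$ or $\lfloor x^\theta\rfloor$, and let $\xi_x=\alpha b_x$. For smooth compactly supported $f$, Poisson summation gives
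\[ P_\ell(f,N)=N^{-\ell}\sum_{\mathbf k\in\Z^{\ell-1}}\widehat f(\mathbf k/N)\sum_{\substack{x_1,\ldots,x_\ell\leq N\\ \text{distinct}}}e\Big(\alpha\sum_{i=1}^\ell u_ib_{x_i}\Big), \]
where $\mathbf u=(k_1,\ldots,k_{\ell-1},-k_1-\cdots-k_{\ell-1})$. In this proof the implied constants may depend on $f$. Put $K=N^{1+1/(20\ell)}$. The term $\mathbf k=\mathbf0$ is $\int f+O(1/N)$, and the terms with $\max|k_i|>K$ contribute $O(1/N)$. Let $E_N(\alpha)$ be the sum of the remaining terms.

Majorize the indicator function of a unit interval $I$ by a translate of a fixed non-negative integrable function whose Fourier transform is supported in $[-1,1]$. Expand the square, and apply Lemma \ref{lem:variance} with $H=\lceil\ell K\rceil$. Since $1+2\ell H\leq H^2$ for large $N$, we obtain
\[ \int_I|E_N(\alpha)|^2\,d\alpha\ll N^{-2\ell}\mathcal N(H)\ll N^{-4/5}. \]
This is summable over the squares $N_j=j^2$. So $P_\ell(f,N_j)\to\int f$ for almost all $\alpha$. Apply this to a countable family of smooth functions which approximate indicator functions of boxes from above and below. For almost all $\alpha$, the same limit then holds for the indicator function of every compact box.

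Let $\mathcal B^-$, $\mathcal B$, $\mathcal B^+$ be compact boxes, each contained in the interior of the next. For $N_j\leq N<N_{j+1}$ with $j$ large, we have $N_j^{-1}\mathcal B^-\subseteq N^{-1}\mathcal B\subseteq N_{j+1}^{-1}\mathcal B^+$. Hence
\[ N_jP_\ell(\mathbf 1_{\mathcal B^-},N_j)\leq NP_\ell(\mathbf 1_{\mathcal B},N)\leq N_{j+1}P_\ell(\mathbf 1_{\mathcal B^+},N_{j+1}). \]
As $N_{j+1}/N_j\to1$, it follows that $P_\ell(\mathbf 1_{\mathcal B},N)$ tends to the volume of $\mathcal B$. Approximation by step functions completes the proof.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}

In the proof of Theorem \ref{thm:main}, the size of $\theta$ was needed only to avoid the exceptional fractions and to secure \eqref{eq:error}. The same argument therefore applies to every irrational $\theta>1$, provided that $\delta\leq N^{-C}$ with $C=C(2s,\epsilon/(2s))$. So for irrational exponents, paucity persists when the exact equation studied in \cite{Har} is relaxed by a power of $N$ which does not depend on the exponent.

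Our results do not reach small exponents when $\delta$ is fixed. The pigeonhole principle gives $I_{s,\theta}(N;1)\gg N^{2s-\theta}$, so the conclusion of Theorem \ref{thm:main} fails for $\theta<s$. The standard heuristic predicts that this is the only obstruction.

\begin{conjecture}
Let $s\geq2$, and let $\theta>s$ be real. Then $I_{s,\theta}(N;1)\sim s!\,N^s$ as $N\to\infty$.
\end{conjecture}

Theorem \ref{thm:main} proves this for $\theta\geq(2s)^{As^2}$, and leaves the remaining range open. We have not optimized $A$. The factor $s^2$ in the exponent reflects the use of $d$ successive polynomials, each of degree up to $T^d$. Allowing the degrees to decrease along the chain might bring the threshold closer to that of Salberger and Wooley, which remains the better one for integer exponents. Likewise, for a fixed $\theta$, Corollary \ref{cor:corr} covers only finitely many orders $\ell$. It therefore does not determine the distribution of the gaps in the sequence $(\alpha x^\theta)$ modulo one.

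\end{document}
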